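\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thma}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{The sharp constant in the singularity of quasiconformal boundary distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nieminen and Uriarte-Tuero estimated the size of the boundary of a quasiconformal image of $\B^n$, outside an exceptional set measured by a regular weight function. We remove the regularity assumptions and determine the best constant in their estimate for weights that decay more slowly than powers. It is given by a critical irrigation problem and, for large $K$ (for all $K$ in the plane, under a mild condition), is proportional to $1/K$. We also characterize all weights for which the Jones--Makarov singularity theorem holds for quasiconformal mappings, and we identify the second order term of the universal integral means spectrum at $t=2$.
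\end{abstract}

\section{Introduction}

The boundary of a simply connected plane domain may have positive area. Jones and Makarov \cite{JM} showed that, under the Riemann mapping, this area comes from a very small part of the circle. By a \emph{weight function} we mean a continuous non-decreasing function $\varphi$ that vanishes only at $0$, and $\Lambda_\varphi$ denotes the associated Hausdorff measure. For a mapping $f$ of the unit ball we write $f^*\Lambda_\varphi\perp\Lambda_\psi$ if there is a set $E\subset\partial\B^n$ with $\Lambda_\varphi(E)=0$ such that the finite radial limits of $f$ outside $E$ form a $\Lambda_\psi$-null set. Lebesgue measure is denoted by $m_n$.

\begin{thma}[\cite{JM}]
For a sufficiently regular weight $\varphi$, all univalent functions $f$ satisfy $f^*\Lambda_\varphi\perp m_2$ precisely when
\begin{equation}\label{JM}
\int_0\Big|\frac{\log\varphi(t)}{\log t}\Big|^2\frac{dt}{t}=\infty .
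\end{equation}
\end{thma}

Nieminen and Uriarte-Tuero \cite{NU} extended this to $K$-quasiconformal mappings of $\B^n$, $n\ge2$, that is, to $W^{1,n}_{\rm loc}$ embeddings with $|Df|^n\le KJ_f$ almost everywhere. Under three regularity conditions on $\varphi$ and $u=\varphi^{-1}$, they showed that $f^*\Lambda_\varphi\perp m_n$ is characterized by the divergence of
\begin{equation}\label{NU}
\mathcal I(r)=\int_r^{r_0}\Big(\frac{u(t)}{u'(t)}\Big)^{n-1}\frac{dt}{t^n}
\end{equation}
as $r\to0$. Their main theorem replaces $m_n$ by $\Lambda_\psi$ with $\psi(r)=r^n\exp(c\,\mathcal I(r))$. The constant $c$ is small and unspecified, and their example rules out a large one. The proof rests on the porosity method of \cite{KR,N}. Kauranen and Koskela \cite{KK} later proved a zero measure theorem for Sobolev mappings, with similar regularity conditions on the modulus of continuity.

In this paper we remove the regularity conditions and find the best constant. We assume only the normalization
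\begin{equation}\label{norm}
\varphi(1)=1,\qquad \varphi(t)/t^{n-1}\ \text{is non-increasing}.
\end{equation}
This is no restriction. A subset of the sphere of diameter $t$ is covered by $C(t/\tau)^{n-1}$ sets of diameter $\tau<t$, so $\varphi$ has the same null sets as $\inf_{\tau\le t}\varphi(\tau)(t/\tau)^{n-1}$. The latter function either vanishes identically, in which case the whole sphere is null, or is a multiple of a weight satisfying \eqref{norm}. Put
$$\Phi(t)=\int_0^t\varphi(\tau)^{1/(n-1)}\,\frac{d\tau}{\tau}.$$

\begin{theorem}\label{criterion}
Let $\varphi$ be any weight function satisfying \eqref{norm}. Then $f^*\Lambda_\varphi\perp m_n$ for every quasiconformal mapping $f$ of $\B^n$ if and only if
\begin{equation}\label{div}
\Phi(1)<\infty\quad\text{and}\quad\int_0\Big|\frac{\log\Phi(t)}{\log t}\Big|^n\frac{dt}{t}=\infty .
\end{equation}
\end{theorem}

The best constant comes from branched transport \cite{X,BCM}. Throughout the paper $\alpha=1-1/n$. A \emph{network} is a finite directed graph in $\R^n$ with straight edges $e$ carrying flows $m_e$. Its \emph{cost} is $\sum|e|m_e^\alpha$. For finitely supported probability measures, let $\mathbf d(\mu,\mu')$ be the infimal cost of a network that carries $\mu$ to $\mu'$. Superposing networks gives the triangle inequality for $\mathbf d$. Divide the unit cube into $N^n$ equal cubes, $N=2^J$, and let $\mathcal E(N)$ be the distance from a unit mass at its centre to the uniform measure on their centres. By scaling, $\mathcal E(NN')\le\mathcal E(N)+\mathcal E(N')$. Hence we may define
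\begin{equation}\label{kappa}
\kappa_n=\lim_{N\to\infty}\frac{\mathcal E(N)}{\log N}=\inf_{N\ge 2}\frac{\mathcal E(N)}{\log N},\qquad \gamma_n=\sigma_n\kappa_n^n .
\end{equation}
Here $\sigma_n=nv_n/2$ is the area of the unit hemisphere and $v_n=m_n(\B^n)$. Logarithmic growth at this exponent also appears in models of river networks \cite{C}. We shall prove that
\begin{equation}\label{bounds}
\gamma_n>\frac n2\Big(2-\frac2n\Big)^n,\qquad\qquad 1<\gamma_2\le\frac{16\pi}{81\log^22}<1.3 .
\end{equation}

Assume that $\Phi(1)<\infty$. Let $\hat a$ be the least concave majorant on $[0,\infty)$ of $a(x)=\alpha\log\big(\Phi(1)/\Phi(e^{-x})\big)$, and define
$$V(k)=\int_0^{\hat a^{-1}(k)}\hat a'(x)^n\,dx,\qquad \psi_A(r)=r^n\exp\Big(A\,V\Big(\log\frac1r\Big)\Big).$$
Condition \eqref{div} is equivalent to $V(\infty)=\infty$. Our main result is the following.

\begin{theorem}\label{main}
Let $\varphi$ satisfy \eqref{norm} and \eqref{div}, and let $\log\Phi(t)/\log t\to0$ as $t\to0$.
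\begin{enumerate}[(i)]
\item If $0\le A<\gamma_n/K$, then $f^*\Lambda_\varphi\perp\Lambda_{\psi_A}$ for every $K$-quasiconformal mapping $f$ of $\B^n$.
\item If $A>\gamma_n/K$ and $K\ge K_0(n)$, then this relation fails for some $K$-quasiconformal $f$. If $n=2$ and $\log\varphi(t)/\log t\to0$, the same is true for every $K\ge1$.
\end{enumerate}
In place of the two limits it suffices that the upper limits be smaller than a positive number depending on $n$, $K$ and $A$. With no hypothesis on these limits, the relation in (i) holds for some $A=A(n,K)>0$.
\end{theorem}

Some lower bound on $K$ is needed in (ii) when $n\ge3$, since $1$-quasiconformal mappings are then M\"obius. We do not determine the threshold for small $K$ in these dimensions, the case $A=\gamma_n/K$, or a closed form for $\kappa_n$.

The theorem is new for conformal mappings as well. Let $B_b(t)$ be the supremum, over bounded univalent $f$, of
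$$\beta_f(t)=\limsup_{r\to1}\frac{\log\int_0^{2\pi}|f'(re^{i\theta})|^t\,d\theta}{\log(1/(1-r))}.$$
Jones and Makarov proved that $B_b(2-\tau)=1-\tau+O(\tau^2)$ as $\tau\downarrow0$. Kraetzer's conjecture $B_b(t)=t^2/4$ was recently disproved at $t=-1$ in \cite{O}. Binder, Ivrii, Prause and Smirnov \cite{BIPS} then proved $B_b(t)\le t^2/4$ on $[-2,2]$, and indicated how to get strict inequality for $0<|t|<2$. Their bound gives the coefficient of $\tau^2$ as at most $1/4$. We identify this coefficient.

\begin{corollary}\label{spectrum}
As $\tau\downarrow0$,
$$B_b(2-\tau)=1-\tau+\frac{\tau^2}{4\pi\kappa_2^2}+o(\tau^2),\qquad\text{where}\quad 0.19<\frac1{4\pi\kappa_2^2}<\frac14 .$$
\end{corollary}

We end the introduction with some examples.

\begin{remark}\rm
(a) For the weights of \cite{NU}, the function $b(x)=\log(1/\varphi(e^{-x}))$ is eventually concave and $b(x)/\log x\to\infty$. Then $a\sim\hat a\sim b/n$, and an integration by parts gives $V(\log\frac1r)\sim n^{-n}\mathcal I(r^n)$. For the critical weight $\varphi(t)=\exp(-(c\log\frac1t)^{\alpha})$ and $\psi(r)=r^n(\log\frac1r)^B$, the threshold in Theorem \ref{main} is
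$$B=\frac{\gamma_n}{K}\cdot\frac{(n-1)^{n-1}c^{n-1}}{n^{2n-1}} .$$
For $\varphi(t)=t^\beta$ the critical dimension is $n-(\gamma_n/K+o(1))(\beta/n)^{n-1}$ as $\beta\to0$.

(b) One cannot replace $\Phi$ by $\varphi$ in \eqref{div}. Take $\varphi(t)\ge t^\beta$, with equality along a sparse sequence $t_j$, and let $\varphi$ be constant on such long intervals below the points $t_j$ that $\Phi=\infty$. Then \eqref{JM} holds, but the singularity fails. For small $\beta$ the example of Section \ref{sharp} is conformal, so doubling alone is not enough in Theorem A.
\end{remark}

\section{Proof of the main result}

Here we prove \eqref{bounds}, Theorem \ref{main}(i) and the sufficiency in Theorem \ref{criterion}. The geodesics leading to a large part of the boundary form a network that irrigates an almost uniform measure. The cost of this network is controlled by its hyperbolic length and by the volume around it, and this volume is missing from the boundary.

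The letters $C,c$ denote positive constants. They may depend on $n$, $K$ and a small parameter $\delta$, whereas the constant in $O(\delta)$ depends only on $n$ and $K$.

\begin{lemma}\label{kappabounds}
We have $\kappa_n>\kappa^*:=2\alpha v_n^{-1/n}$ and $\kappa_2\le4/(9\log2)$. Hence \eqref{bounds} holds.
\end{lemma}

The use of the logarithm in the proof was suggested by the potential in \cite{BIPS}, and \eqref{bath} is a stable form of an estimate of Ahlfors and Beurling \cite{AB}.

\begin{proof}
Consider a network for $\mathcal E(N)$. By concavity we can remove cycles without increasing the cost, so we assume that it is a tree. For a point $p$ of an edge, let $v$ be the direction of the flow and $m(p)$ its size. Let $B(p)$ be the union of the small cubes whose centres lie beyond $p$, so that $m_n(B(p))=m(p)$. The derivative of $-\log|\xi-p|$ along the edge is $\omega_p(\xi)=(\xi-p)\cdot v/|\xi-p|^2$. Integrate it from the root to the centre of the cube containing $\xi$, and then integrate in $\xi$. This gives
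\begin{equation}\label{ident}
\int\Big(\int_{B(p)}\omega_p\,dm_n\Big)|dp|=\log N+O(1).
\end{equation}
The set $D(p)=\{\omega_p>1/R\}$ is a ball of diameter $R$, with $p$ on its boundary and inner normal $v$ there. Choose $R=R(p)$ so that its volume is $m=m(p)$. In polar coordinates, $\int_{D(p)}\omega_p=m/(\alpha R)=m^\alpha/\kappa^*$. Put $\beta(p)=m_n(B(p)\triangle D(p))/m$. The set $\{|R\omega_p-1|<t\}$ has volume at most $Ctm$ for $t\le1/2$. Therefore
\begin{equation}\label{bath}
\frac{m^\alpha}{\kappa^*}-\int_{B(p)}\omega_p=\int_{B(p)\triangle D(p)}\Big|\omega_p-\frac1R\Big|\ge c\,\beta(p)^2m^\alpha .
\end{equation}

Let $W(p_0)$ be the part of the tree beyond $p_0$ within tree distance $R(p_0)/4$. We claim that
\begin{equation}\label{rigid}
\beta(p_0)^2+m(p_0)^{-1-1/n}\int_{W(p_0)}\beta^2m\,|dp|\ge c .
\end{equation}
Suppose that the left side tends to $0$ along a sequence of trees and points. Rescale so that $p_0$ and the ball $D_0=D(p_0)$, of volume $1$ and diameter $R$, are fixed. Since $\beta(p_0)\to0$, the size of the small cubes tends to $0$. Let $p_i$ be the points beyond $p_0$ at tree distance $s<R/4$. Along a subsequence, $\sum_im_n(B(p_i)\triangle D(p_i))\to0$ for almost every $s$. The sets $B(p_i)$ are disjoint, lie in $B(p_0)$, and cover $B(p_0)\setminus B(p_0,R/2)$. At most $4^n$ of the balls $D(p_i)$ leave $B(p_0,R/2)$. Any limit of these is thus a finite family of balls in $D_0$ that covers almost all of $D_0\setminus B(p_0,R/2)$. A smaller ball in $D_0$ touches $\partial D_0$ at most once, so one of them is $D_0$.

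The points with $m>1/2$ form a single path $p(s)$, and we have shown that $D(p(s))\to D_0$ for almost every $s$. The distance from $p(s)$ to the centre of $D_0$ is $1$-Lipschitz. It tends to $R/2$, while its derivative tends to $-1$ almost everywhere. This contradiction proves \eqref{rigid}.

Multiply \eqref{rigid} by $m(p_0)^\alpha$ and integrate over the tree. If $p\in W(p_0)$ is at tree distance $s$ from $p_0$, then $m(p_0)\ge\max\{m(p),cs^n\}$. So the integral of $m(p_0)^{-2/n}$ over all such $p_0$ is at most $Cm(p)^{-1/n}$. We obtain $\int\beta^2m^\alpha\ge c\int m^\alpha$, and \eqref{ident} and \eqref{bath} give $\kappa_n>\kappa^*$.

For the upper bound, take a $2\times\frac12$ rectangle with a unit source at the midpoint of a short side. On each side of its long axis lie $32$ rectangles of size $\frac14\times\frac1{16}$, each with a short side on the axis. Supplying the midpoints of these sides along the axis costs
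$$\frac2{32}\Big(\frac12+\sum_{j=1}^{31}\sqrt{j/32}\Big)\le\frac43 .$$
The cost is proportional to area. Iterating, we get $\mathcal E(8^l)\le4l/3+O(1)$.
\end{proof}

Next we localize the definition of $\kappa_n$.

\begin{lemma}\label{local}
Let $Q$ be a cube of side $\ell$ and $N=2^J$. Consider a random point $y\in Q$ and a random path made of edges from a finite list. Assume that each of the $N^n$ subcubes of $Q$ contains $y$ with probability $(1\pm J^{-2})N^{-n}$. Assume also that the path starts within $2\ell/N$ of $\partial Q$ and ends within $\ell/N$ of $y$. If $\pi_e$ is the probability that the path uses $e$, then
$$\sum_e\frac{|e|}{\ell}\min\{\pi_e^\alpha,N\pi_e\}\ge\kappa_n\log N-C(n).$$
\end{lemma}

\begin{proof}
Let $\ell=1$ and $M=N^n$. Moving $M$ atoms of mass $1/M$ a distance $O(1/N)$ costs $O(1)$. Using the tree of dyadic centres, we see that any two measures in $Q$ made of $M$ such atoms satisfy
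\begin{equation}\label{dyadic}
\mathbf d(\mu,\mu')\le C+C\sum_{l=1}^J2^{-l}\sum_{q}|\mu(q)-\mu'(q)|^\alpha ,
\end{equation}
where $q$ runs over the dyadic cubes of side $2^{-l}$.

Take $M$ independent samples and send mass $1/M$ along each path. Let $n_e$ be the number of paths that use $e$. By Jensen's inequality and $n_e^\alpha\le n_e$, the expectation of $(n_e/M)^\alpha$ is at most $\min\{\pi_e^\alpha,N\pi_e\}$.

We complete this network to a competitor for $\mathcal E(N)$. Move the starting points to $\partial Q$. Only $C2^{l(n-1)}$ cubes of side $2^{-l}$ meet $\partial Q$, so by \eqref{dyadic} these points can be supplied from the centre at cost $C+C\sum2^{-l/n}$. Move the end points to the sampled points $y$. Their empirical measure $\mu$ satisfies
$$\mathbb E|\mu(q)-2^{-nl}|\le2^{-nl}\big(J^{-2}+C2^{n(l-J)/2}\big).$$
Since $\alpha\ge1/2$, \eqref{dyadic} shows that $\mu$ has bounded expected distance from the uniform measure on the centres. The lemma follows from $\mathcal E(N)\ge\kappa_n\log N$.
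\end{proof}

We measure the missing volume by entropy, as in \cite{S}. The next lemma is a variant of an inequality of Harremo\"es \cite{H}.

\begin{lemma}\label{entropy}
Let $1=\rho_0,\rho_1,\dots,\rho_g$ be a non-negative martingale and $\rho^*=\max_l\rho_l$. Then $\int_{\{\rho_g=0\}}\rho^*\le\int\rho_g\log\rho_g$.
\end{lemma}

\begin{proof}
The function $U(s,x)=s-x-x\log s$ is affine in $x$, and $U(\max\{s,x\},x)\le U(s,x)$. By induction, $\int U(\rho^*,\rho_g)\le U(1,1)=0$. Finally, $U(s,x)+x\log x$ is non-negative and equals $s$ at $x=0$.
\end{proof}

From now on we replace $\B^n$ by the upper half-space $\Hh^n$ with its hyperbolic metric. For a $K$-quasiconformal $f:\Hh^n\to\Omega$, write $d(z)=\dist(f(z),\partial\Omega)$, and let $B_z$ be the unit hyperbolic ball about $z$. We use the standard distortion estimates \cite{GO,V1}: if $z,z'$ are at hyperbolic distance at most $H$, then
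\begin{equation}\label{koebe}
|f(z)-f(z')|+d(z')\le C(n,K,H)\,d(z),\qquad d(z)^n\le C(n,K)\,m_n(f(B_z)).
\end{equation}
We also use the modulus inequality $M(\Gamma)\le KM(f\Gamma)$ for curve families \cite{V1}.

\begin{proposition}\label{key}
For every small $\delta>0$ there is $\ep_0=\ep_0(n,K,\delta)>0$ with the following property. Let $f:\Hh^n\to\Omega$ be $K$-quasiconformal and $R\ge1$. Let $\ep:[0,k]\to[k^{-2},\ep_0]$ be non-increasing, let $X:[0,k]\to[0,\infty)$ be continuous and non-decreasing, and assume that
\begin{equation}\label{budget}
\ep(0)^nX(0)+\int_0^k\ep^n\,dX\le W+R,\qquad\text{where}\quad W=\int_0^k\ep(s)^{n-1}ds .
\end{equation}
Let $F\subset\partial\Omega\cap B(0,R)$. Suppose that for each $y\in F$ there is $p\in\R^{n-1}$, $|p|\le R$, with
\begin{equation}\label{access}
|f(p+e^{-X(s)}e_n)-y|\le e^{-s}\qquad(R\le s\le k).
\end{equation}
Then $F$ is covered by $C_fr^{-n}\exp\big(-(\gamma_n/K-O(\delta))W\big)$ cubes of side $r=e^{-(1+\delta)k}$, where $C_f$ depends only on $f$, $R$ and $\delta$.
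\end{proposition}

\begin{proof}
We choose large constants $H,L,G,J$ in this order, depending on $n,K,\delta$, and then $\ep_0$. Put $N=2^J$, $\Delta=(J+G)\log2$ and $s_j=j\Delta$. We may assume that $F$ lies in the unit cube.

\emph{Step 1: the measure.} Consider the dyadic cubes meeting $F$ whose side lies in $(r/2,r]$, and let $e^{-D}$ be their total volume. We need a lower bound for $D$. Pick a point of $F$ in each cube, and let $\mu$ be the uniform probability measure on these points. The densities $\rho_Q=\mu(Q)/m_n(Q)$, down to this generation, form a martingale with final entropy $D$.

Consider the indices $j\ge j_0$ with $s_{j+1}\le k$, where $j_0=j_0(f,R,\delta)$ is large. A dyadic cube $Q$ of side $e^{-s_j}$ is \emph{good} if $\rho_Q\ge\delta$ and all its subcubes of side $e^{-s_{j+1}}$ have density $(1\pm J^{-2})\rho_Q$. We then put $\ep_Q=\ep(s_{j+1})$. The cubes with $\rho_Q<\delta$ have total mass at most $\delta$ for each $j$. A cube that violates the second condition contributes at least $c\mu(Q)$ to the increase of the entropy, by Pinsker's inequality. Hence
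\begin{equation}\label{good}
\Delta\sum_{Q\ \rm good}\ep_Q^{n-1}\mu(Q)\ge(1-\delta)W-C\ep_0^{n-1}D-C_f .
\end{equation}

\emph{Step 2: the tree.} Give the mass of each chosen point $y$ to a point $p(y)$ as in \eqref{access}, and put $t_i=e^{-iL}$. The points $p(y)$ are the nodes of a very deep level. To pass from level $i$ to level $i-1$, choose a heaviest unassigned node and promote it to level $i-1$. Its children are all the unassigned nodes within distance $t_{i-1}$, itself included, and its mass is the sum of theirs. Repeat until all nodes are assigned, and continue up to level $0$. The nodes of level $i$ are $t_i$-separated, and the ancestor of $p(y)$ at level $i$ lies within $2t_i$ of $p(y)$.

To a node $v=(p,i)$ we attach the point $z_v=p+t_ie_n$. The balls $B_{z_v}$ have overlap at most $C(n)$. A node $v$ with parent $u$ defines an edge $e=[f(z_u),f(z_v)]$, whose flow $m_e$ is the mass of $v$. The edge is \emph{vertical} if $u$ and $v$ have the same $p$. Otherwise $v$ has at most half the mass of $u$.

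For a vertical edge ending at $(p,i)$ let
$$U_e=\{p+t\zeta:\ |\zeta|=1,\ \zeta_n>1/H,\ Ht_i<t<t_{i-1}/2\},$$
and for the other edges let $U_e=\emptyset$. These sets are disjoint. For large $H$, the radial segments of $U_e$ have modulus at least $(1-\delta)\sigma_nL^{1-n}$. By the modulus inequality, the infimum $\lambda$ of the lengths of their images satisfies $\lambda^n\le(1+O(\delta))K\sigma_n^{-1}L^{n-1}m_n(f(U_e))$. Their end points lie within hyperbolic distance $C(H)$ of $z_u$ and $z_v$. So \eqref{koebe} gives, for vertical edges,
\begin{equation}\label{length}
|e|^n\le(1+O(\delta))\frac{KL^{n-1}}{\sigma_n}\,m_n(f(U_e))+C_1\big(m_n(f(B_{z_u}))+m_n(f(B_{z_v}))\big),
\end{equation}
with $C_1$ independent of $L$. Each node belongs to at most two vertical edges. For the other edges, $|e|^n\le Cm_n(f(B_{z_v}))$.

\emph{Step 3: the cost from below.} Let $Q$ be good, of side $\ell=e^{-s_j}$, and let $Q^-$ consist of its points at distance more than $2\ell/N$ from $\partial Q$. For a chosen point $y\in Q$, follow the branch of $p(y)$ down to the level $\lfloor X(s_{j+1})/L\rfloor$. Keep the part that starts at the last vertex outside $Q^-$. Such a vertex exists, because the vertices of level $0$ are far from $\partial\Omega$ when $j\ge j_0$. We say that $Q$ \emph{uses} the edges that are kept. Let $m_{e,Q}\le\min\{m_e,\mu(Q)\}$ be the mass of the points $y\in Q$ for which $e$ is kept.

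Every point of $Q$ lies within $\sqrt n\,2^{-G}\ell/N$ of $\partial\Omega$. For large $G$, \eqref{koebe} shows that the set $f(U_e\cup B_{z_u}\cup B_{z_v})$ has diameter at most $\ell/N$ whenever $Q$ uses $e$. In particular it lies in $Q$. By \eqref{koebe} and \eqref{access}, the path also ends within $\ell/N$ of $y$. Thus Lemma \ref{local} applies, and for large $J$ it yields
\begin{equation}\label{cost}
(\kappa_n-\delta)\Delta\,\mu(Q)\le\sum_e|e|\min\big\{\rho_Q^{1/n}m_{e,Q}^\alpha,\ Nm_{e,Q}/\ell\big\}.
\end{equation}
We multiply by $\ep_Q^{n-1}$ and sum over the good cubes.

\emph{Step 4: the cost from above.} Each path has at most $X(k)\le k^{2n}(k+R)$ edges. Hence the edges with $d(z_v)\le Cr$ contribute at most $Cre^kX(k)\le C_f$, and we discard them. For the remaining edges, $f(U_e\cup B_{z_u}\cup B_{z_v})$ lies in the set where the final density vanishes. On it we have $\rho^*\ge\rho_e$, where $\rho_e$ is the largest density of a cube using $e$. By \eqref{length} and Lemma \ref{entropy}, for large $L$,
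\begin{equation}\label{volume}
\sum_{\rm vertical}\rho_e|e|^n\le(1+O(\delta))\frac{KL^{n-1}}{\sigma_n}D,\qquad\sum_{\rm other}\rho_e|e|^n\le CD .
\end{equation}

Let $\chi(t)=\min\{1,Nt^{1/n},t^{-\alpha}\}$. The term of $e$ in \eqref{cost} is at most $|e|\rho_e^{1/n}m_e^\alpha\chi(m_e/\mu(Q))$. So the total is at most
$$\sum_e|e|\rho_e^{1/n}m_e^\alpha\vartheta_e^{n-1},\qquad\text{where}\quad\vartheta_e^{n-1}=\sum_{Q\text{ uses }e}\ep_Q^{n-1}\chi\big(m_e/\mu(Q)\big).$$
The cubes using $e$ are nested and good, so the mass drops by a factor of at least $N^n2^{nG-1}$ from each to the next. Hence $\sum_Q\chi(m_e/\mu(Q))\le1+\delta$ for large $G$. If $e$ ends at level $i$, it follows that $\vartheta_e\le(1+\delta)\max\{\ep(s):X(s)\ge iL\}$. The flows of one level add up to $1$, so \eqref{budget} gives
\begin{equation}\label{depth}
\sum_em_e\vartheta_e^n\le(1+O(\delta))(W+R)/L .
\end{equation}

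For the non-vertical edges we need a better bound. Write $m_e=e^{-ns_e}$. Since $\rho_Q\ge\delta$, we have $\chi(m_e/\mu(Q))\le C\min\{1,e^{s_j-s_e}\}$. Together with the monotonicity of $\ep$ and the bound on $\sum_Q\chi$, this gives
$$\vartheta_e^n\le C\int_0^k\ep(s)^ne^{-|s-s_e|}\,ds .$$
Along a branch, $s_e$ increases by at least $(\log2)/n$ from one non-vertical edge to the next. Summing along each branch and averaging, we get
\begin{equation}\label{light}
\sum_{\rm other}m_e\vartheta_e^n\le C\int_0^k\ep^n\,ds\le C\ep_0W .
\end{equation}

Now apply H\"older's inequality to the two classes of edges. From \eqref{good} and \eqref{cost}--\eqref{light},
$$(\kappa_n-O(\delta))W\le(1+O(\delta))\Big(\frac{KD}{\sigma_n}\Big)^{1/n}(W+R)^\alpha+C\ep_0^\alpha D^{1/n}W^\alpha+C\ep_0^{n-1}D+C_f .$$
If $D\le\gamma_nW/K$ and $\ep_0$ is small, the two middle terms on the right are at most $\delta W$. Thus either $W\le C_f$ or $D\ge(\gamma_n/K-O(\delta))W$, as required.
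\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i) and of the sufficiency in Theorem \ref{criterion}]
By \eqref{norm}, $\Phi\ge\varphi^{1/(n-1)}$, so $0<a'\le1$. Put $X_0=a^{-1}$, $X=\hat a^{-1}$ and $\ep=1/X'$, with the left derivative. Then $X$ is convex, $\ep$ decreases to $\ep_\infty=\limsup_{x\to\infty} a(x)/x$, and $V(k)=\int_0^k\ep^{n-1}ds$ is concave.

We first check that \eqref{div} means $V(\infty)=\infty$. If $\hat a'\in L^n$, then $a/x\in L^n$ by Hardy's inequality. Conversely, $\hat a'(x)\le\hat a(x)/x\le2\sup_{y\ge x}a(y)/y$, so that
$$\hat a'(x)^n\le C\int_x^\infty\Big(\frac{a(y)}y\Big)^n\frac{dy}y .$$
Integration in $x$ gives the other implication.

Next we define the exceptional set. For a dyadic cube $I\subset[0,1]^{n-1}$ of side $\ell(I)$, let $z_I$ be the point at height $\ell(I)$ above its centre, and let $d_I=d(z_I)$. For $R\in\mathbb N$, the sum of $d_I^n$ over the cubes with $|f(z_I)|\le R$ is finite by \eqref{koebe}. Let $E_R$ be the set of points $\xi$ at which the sum of $d_I^n/\varphi(\ell(I))$, over such cubes $I\ni\xi$, diverges. Omit all cubes above a given generation and fix $t\in(0,1)$. The cubes at which the partial sums first exceed $t$ cover $E_R$. The average in $t$ of $\sum\varphi(\ell(I))$ over this cover is at most a tail of $\sum d_I^n$. Hence $E=\bigcup_R E_R$ is $\Lambda_\varphi$-null.

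If $\xi\notin E$ and the limit $f(\xi)$ is finite, then \eqref{koebe} and H\"older's inequality give
$$|f(\xi+te_n)-f(\xi)|\le C\sum_{I\ni\xi,\ \ell(I)\le t}d_I=o\big(\Phi(t)^\alpha\big).$$
So the limits outside $E$ form a countable union of sets $F$, each satisfying \eqref{access} with $X_0$ in place of $X$, for some $R$ and all $k$.

Suppose that $\ep_\infty=0$. The contact set $\{X_0=X\}$ is then unbounded, and $\ep$ is constant on its complementary intervals. Since $V(\infty)=\infty$, we have $\ep(s)\ge s^{-2}$ for arbitrarily large $s$. Passing to the next contact point, we find arbitrarily large contact points $k$ with $\ep(k)\ge k^{-2}$. For these, integration by parts gives
$$\int_0^k\ep^n\,dX_0=\int_0^k\ep^n\,dX=V(k).$$
Apply Proposition \ref{key} to $X_0$ and $\min\{\ep,\ep_0\}$. The truncation changes the integrals by a bounded amount, which we absorb in $R$. Since $V((1+\delta)k)\le(1+\delta)V(k)$, the resulting cover of $F$ has $\psi_A$-sum at most
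$$C_f\exp\big((A-\gamma_n/K+O(\delta))V(k)\big).$$
For small $\delta$ this tends to $0$.

Suppose that $\ep_\infty>0$, so that $V(k)\sim\ep_\infty^{n-1}k$. Use the constant function $\ep_1=\min\{\ep_0,(1-\delta)\ep_\infty\}$ in the proposition. There are arbitrarily large $k$ with $X_0(k)\le k/\ep_1$, and \eqref{budget} holds for them. If $\ep_\infty\le\ep_0$, then $W\ge(1-O(\delta))V(k)$ and we conclude as before. In any case $W\ge c(n,K)V(k)$ for a fixed $\delta$, which gives the last assertion of Theorem \ref{main}. The sufficiency in Theorem \ref{criterion} follows.
\end{proof}

\section{Sharpness of the results}\label{sharp}

We now prove Theorem \ref{main}(ii), the necessity in Theorem \ref{criterion}, and Corollary \ref{spectrum}. As in \cite{JM,N,V2}, the examples are trees of thin tubes. Our tubes follow an almost optimal network and have prescribed dilatation. Where $\varphi$ is irregular, we slit them lengthwise into cables. The constant $K_0=K_0(n)$ will be enlarged finitely many times.

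Let $F:\Hh^n\to\R^n$ be a quasiconformal embedding. A \emph{cell} is an open cube $Q$, of side $\ell$, that is disjoint from the image and has a \emph{port}. The port is a half-ball in the image, of radius $\rho\le\ell/4$, whose flat side is centred on a face of $Q$. We require that $F^{-1}$ map it by a M\"obius transformation onto a hyperbolic half-space. The \emph{base point} of a half-ball is the point at half its height above the centre. The \emph{depth} of the cell is the hyperbolic distance from $e_n$ to the preimage of the base point of its port, plus $C_0\log(\ell/\rho)$. Here $C_0=C_0(n,K,\delta)$ is large, and the added term pays in advance for passing through the port.

To \emph{refine} a cell means to change $F$ on the preimage of the port, enlarging the image only inside $Q$, so that $Q$ contains new cells with disjoint closures and disjoint ports. We describe two refinements.

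A \emph{capsule} of radius $w$ is the closed $w$-neighbourhood of a segment. Let $\Theta$ be Lambert's equal-area projection of the hemisphere, scaled to have image $\overline{\B}{}^{n-1}$. Its Jacobian is $v_{n-1}/\sigma_n$. Put $\lambda_0=\sup|D\Theta|$. For $\lambda\ge\lambda_0$, the tube mapping
\begin{equation}\label{tube}
t\zeta\mapsto w\big(\Theta(\zeta),\lambda\log t\big),\qquad|\zeta|=1,
\end{equation}
has dilatation $K'=\lambda^{n-1}\sigma_n/v_{n-1}$ when suitably oriented. If $n=2$, every $K'\ge1$ occurs.

\begin{lemma}\label{capsules}
Consider a finite rooted tree of capsules with disjoint interiors, each touching its parent. Mark one contact point for each such pair, an entrance on the boundary of the root, and some exits on the boundaries of the capsules. Suppose that the marked points $p$ have disjoint balls $B(p,\rho_p)$, each meeting only the capsules to which $p$ is assigned, and that $\rho_p$ is smaller than their radii.

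Then there is a $\max\{K_0,(1+\delta)K'\}$-quasiconformal embedding of $\Hh^n$ into the union of the capsules and balls, with the following properties. In the ball about the entrance or an exit $p$, the image lies on one side of the tangent plane and contains a half-ball of radius $c\rho_p$ on which the inverse is M\"obius. The hyperbolic distance between the preimages of the base points at the entrance and at an exit is at most
\begin{equation}\label{chain}
\sum\Big(\frac{|p-p'|}{\lambda w}+C\log\frac{2w}{\rho_p}+C\log\frac{2w}{\rho_{p'}}\Big).
\end{equation}
The sum is over the capsules of the chain joining them; $w$ is the radius, and $p,p'$ are the points where the chain enters and leaves.
\end{lemma}

\begin{proof}
First parametrize each capsule by its own copy of $\Hh^n$. On the cylindrical part use \eqref{tube}, letting the axial stretch decrease to $\lambda_0$ within a bounded distance of the ends. On the two caps use a fixed rotationally symmetric diffeomorphism that matches this to first order. The dilatation is at most $\max\{K_0/2,K'\}$. After M\"obius normalization and scaling, the mappings have uniform $C^{1,1}$ bounds near every boundary point.

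Next we straighten the mapping at each marked point, taken as the origin in both source and target. With a cutoff, replace it near $0$ by its differential $M$. On a small enough ball this is an arbitrarily small Lipschitz perturbation. The image stays on one side of the tangent plane, because the capsule is convex. Let $M_\tau=O_\tau(M^TM)^{\tau/2}$, $0\le\tau\le1$, where the rotations $O_\tau$ are chosen smoothly so that $M_1=M$ and $M_\tau\Hh^n=M\Hh^n$. The dilatation of $M_\tau$ is at most that of $M$. On a smaller ball replace $Mz$ by $M_{\tau(|z|)}z$, where $\tau$ passes slowly from $1$ to $0$ as $\log|z|$ decreases. These changes multiply the dilatation by at most $1+\delta$, and they make the mapping a similarity onto a half-ball of radius $c\rho_p$.

At a contact point we now have two opposite half-balls. Remove from the two copies of $\Hh^n$ the hyperbolic half-spaces corresponding to the halves of a slightly smaller ball, which we scale to be $\B^n$. Insert between the copies the half-shell $\{1<|z|<2\}\cap\Hh^n$. Map it onto $\B^n\setminus\{z_n=0,\ |z|\ge1/2\}$ by a fixed rotationally symmetric quasiconformal mapping, which takes its two hemispheres to the two halves of $\partial\B^n$ by M\"obius transformations. We call this a \emph{neck}. The pieces are glued isometrically along hyperplanes, so the result is again $\Hh^n$. To obtain \eqref{chain}, go in each capsule from $p$ to the axis, along the axis, and then to $p'$.
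\end{proof}

\begin{lemma}\label{pattern}
Let $\kappa'>\kappa_n$. There are $N=2^J$ and an embedded polygonal tree in the open unit cube, rooted at the centre and having the centres of the $N^n$ subcubes among its vertices, with weights $w_e>0$ such that
$$\sum_e|e|w_e^{n-1}\le\kappa'\log N,\qquad\sum_{e\in\Gamma}\frac{|e|}{w_e}\le\kappa'\log N$$
for every path $\Gamma$ from the root.
\end{lemma}

\begin{proof}
Take a tree network for $\mathcal E(N_0)$ with cost $\mathcal C<\kappa'\log N_0$, projected into the convex hull of the centres, and put $w_e=m_e^{1/n}$. The first sum is $\mathcal C$. The second sum $z$, for the path to a random centre, has mean $\mathcal C$. Let $z^*$ be its maximum.

Iterate the network $l$ times, scaling the weights with the cubes. The path sums are then sums of independent copies of $z$. In each cube of generation $j$ whose centre is reached with a path sum above $j\mathcal C+l^{2/3}$, multiply the weights by $z^*/\mathcal C$. By induction, all path sums are now at most $l\mathcal C+l^{2/3}+z^*$. By Chebyshev's inequality only a fraction $O(l^{-1/3})$ of the cubes is affected, so the first sum is $(1+o(1))l\mathcal C$. Finally, put vertices at the crossings, give overlapping edges the largest of their weights, and keep a tree of shortest paths for the lengths $|e|/w_e$. Take $N=N_0^l$ with $l$ large.
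\end{proof}

\begin{lemma}[Tree refinement]\label{treeblock}
Let $K\ge K_0$ and $\delta>0$. Let $\ep$ be small enough, depending on $n,K,\delta$, and let $\log^2(1/\ep)\le T\le\ep^{1-n}$. A cell of side $\ell$ has a $K$-quasiconformal refinement into equal cells with side between $c\ep e^{-T}\ell$ and $e^{-T}\ell$. They fill at least the fraction
$$1-(\gamma_n/K+\delta)T\ep^{n-1}-2nT^{-1/2}$$
of the cell, and the depth increases by at most $(1+\delta)T/\ep$. The ratio of port radius to side is at least $\ep^C$.
\end{lemma}

\begin{proof}
Let $\ell=1$. Choose $K'<K$ close to $K$ and $\kappa'>\kappa_n$ close to $\kappa_n$. Fix the tree of Lemma \ref{pattern} and put $\eta=\kappa'\ep/\lambda$. Constants may depend on these choices of $K'$ and the tree, but not on $\ep$ or $T$.

\emph{The capsules.} The root capsule has radius $\ep$, contains the centre of the cell, and touches its boundary at the centre of the port. This is the entrance. Let $Z$ denote the union of the capsules built so far. To \emph{grow} an edge from $u$ to $v$ with radius $w$, we do nothing if $\overline B(v,w)$ meets $Z$. Otherwise we slide this ball straight towards the point of $Z$ nearest to $u$ until it first touches $Z$. The swept set is a new capsule, and its parent is a capsule that it touches. In both cases $\dist(v,Z)\le w$ afterwards. For a marked point $p$, let $w_p$ be the least radius of a capsule to which it is assigned.

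Stage $j$, for $0\le j<j_1=\lceil T/\log N\rceil$, concerns the cubes of side $r_j=N^{-j}$. First discard, with all their subcubes, those that meet $B(p,w_p)$ for some marked point with $w_p\ge r_j$. In each remaining cube place a scaled copy of the tree, and grow its edges from the root outwards with radii $\eta r_jw_e$. The centre of the cube is already within $C\ep r_j$ of $Z$. So each new capsule lies within $C\ep r_j$ of its edge, and in particular inside the cube.

The last stage concerns the cubes of side $r=N^{-j_1}$, discarded by the same rule. Divide each remaining one into $S^n$ subcubes of side $\varsigma=r/S$, where $S\asymp1/\ep$ is even. Consider the edges of the lattice of step $\varsigma/2$ that lie in the faces of these subcubes and in the interior of the big cube. Take a tree of shortest paths from the centre in this graph, and grow its edges with radius $g\varsigma$, where $g=T^{-1/2}$. The paths have at most $CS$ edges and the capsules have length at most $C\varsigma$. So the growing can be done in $CS$ rounds, in each of which the new capsules are far apart.

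Let $Z_0$ be the union of the capsules before the last stage. At distance more than $C\varsigma$ from $Z_0$, the new capsules follow their edges exactly and touch each other on these edges. Shrink each subcube in this region concentrically by the factor $1-2g$. It then touches a capsule at the centre of one of its faces, and we mark this point as an exit. These cubes will be the new cells.

\emph{The mapping.} Put $\rho_p=\ep^{n+1}w_p$. By the discarding rule, any capsule that meets $B(p,w_p)$ has radius at least $c\ep^nw_p$. If three balls with radii at least $w$ have disjoint interiors and two of them touch at $p$, then the third is at distance at least $w/2$ from $p$. At the entrance and the exits, the far side of the face plays the role of one ball. Hence $B(p,2\rho_p)$ meets no further capsule, and Lemma \ref{capsules} applies. We join its entrance to the port by a neck.

\emph{The volume.} Use $(w+C\varsigma)^{n-1}\le(1+\delta')w^{n-1}+C\varsigma^{n-1}$ with a small $\delta'$. The capsules of $Z_0$ have total length at most $Cr^{1-n}$. So the $C\varsigma$-neighbourhood of $Z_0$ has volume at most
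$$(1+\delta')v_{n-1}\eta^{n-1}\kappa'T+C\ep^{n-1}+CT\ep^n=\Big((1+\delta')\frac{\sigma_n\kappa'^n}{K'}+o(1)\Big)T\ep^{n-1}$$
as $\ep\to0$. The discarded cubes have volume at most $C\sum w_p^n\le CT\ep^n$, the sum being over the points marked before the last stage. The shrinking removes at most $2ng$.

\emph{The depth.} The tree of Lemma \ref{pattern} is embedded. So a capsule of stage $j<j_1$ has as its parent either a capsule of an earlier stage, or a capsule of the same stage belonging to an edge with vertex $u$. In the second case the contact point is within $C\ep r_j$ of $u$. Thus, in one stage, a chain follows a path of the tree up to $C$ detours of length $C\ep r_j$. The first terms in \eqref{chain} therefore contribute at most
$$\frac{\kappa'\log N}{\lambda\eta}+C=\frac{\log N}{\ep}+C$$
per stage. Along a chain the radii decrease up to bounded factors, so the logarithmic terms of these stages add up to at most $CT\log(1/\ep)$. The root capsule, the last stage and the new port contribute at most $C\ep^{-1}(T^{1/2}+\log(1/\ep))$. The old port has been paid for. The total is $(1+o(1))T/\ep$.
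\end{proof}

For the second refinement, put $q=2^n$ and $b=2^{n-1}$, so that $q^{n-1}=b^n$.

\begin{lemma}[Cable refinement]\label{cable}
Let $s$ be large and $h_i^0=(s+i)^2$. Suppose that $h_1,\dots,h_I\ge0$ and that
\begin{equation}\label{partial}
\sum_{j\le i}q^{-j}(h_j-h_j^0)\le0\quad\text{for }i\le I,\ \text{with equality for }i=I .
\end{equation}
A cell of side $\ell$ and depth $x$ has a $K_0$-quasiconformal refinement into $b^{nI}$ cells of side $\ell_I$, where $\ell_i=\ell b^{-i}\prod_{j\le i}(1-C/h_j^0)$. Their depth is at most
$$x+I\log q+h_1+\dots+h_I+C\log(s+I).$$
For each $i\le I$, the new cells are evenly distributed among $b^{ni}$ disjoint cubes of side $\ell_i$. The preimages of their ports are evenly distributed over $b^{ni}$ disjoint subsets of $\partial\Hh^n$. These are images of cubes under a M\"obius transformation of bounded distortion, and their diameters are at least
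$$\exp\big(-x-i\log q-h_1-\dots-h_{i-1}-C\log s\big).$$
\end{lemma}

\begin{proof}
Given $h=(h_0,\dots,h_I)$, define a \emph{comb} $D(h)$ as follows. Start with a column of length $h_0$ below $(-1,1)^{n-1}$. For $i=1,\dots,I$, divide the end of each column into $q^{n-1}$ equal open cubes, and continue each of them as a separate column of length $q^{-i}h_i$. Take $h_0^0=h_0$. By \eqref{partial}, $D(h)$ and $D(h^0)$ have the same total length, and the walls between the columns begin no later in $D(h)$. Thus $D(h)\subset D(h^0)$.

The comb has an explicit parametrization. On $\Hh^n$ put $\|z\|=\max_{i<n}|z_i|+z_n$, and call $\{\|z\|<1\}$ the \emph{tent} over $(-1,1)^{n-1}$. For $\|\zeta\|=1$ define
$$\Psi(t\zeta)=\begin{cases}t\zeta,&t\ge1,\\ \zeta+(\log t)e_n,&e^{-h_0}\le t\le1,\\ e^{h_0}t\zeta-h_0e_n,&t\le e^{-h_0}.\end{cases}$$
This maps $\Hh^n$ onto $\Hh^n$ with the first column attached, and its dilatation depends only on $n$. On the inner tent it is a similarity. Repeat the construction, with $h_1$, in the disjoint tents over the $q^{n-1}$ subcubes of the base of the inner tent, and so on. The dilatations do not multiply, since each change is made where the mapping is a similarity. The tents of generation $i$ have size $q^{-i}e^{-h_0-\dots-h_{i-1}}$.

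It remains to embed $D(h^0)$ in the cell. Take $h_0=C\log(\ell/\rho)+C\log s$. Map the first column onto a frustum that widens from a small cube in the flat side of the port to the width $\ell/h_1^0$. Suppose that a column of generation $i-1$ ends at the centre of a face of a cube of side $\ell_{i-1}$. This cube contains $b^n$ subcubes of side $\ell_i$, separated by corridors whose width is a large multiple of $\ell_{i-1}/h_i^0$. Shear the $b^n$ next columns apart. Lead them through the corridors as disjoint tubes, of width comparable to $\ell_{i-1}/h_i^0$ and length comparable to $\ell_{i-1}$, each ending perpendicularly at the centre of a face of its subcube. In the plane we assign the subcubes in their cyclic order along a spanning tree of the corridors. The shears and bends come from a fixed finite list of piecewise linear models, and the straight parts are stretched by bounded factors. So the dilatation depends only on $n$. We make the embedding a similarity near the end of each last column, which provides the new ports.

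Restrict this embedding to $D(h)$ and compose it with the parametrization, placed in a small tent inside the old port. The stated bounds follow from the sizes of the tents.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and of the necessity in Theorem \ref{criterion}]
Let first $K\ge K_0$. When $\Phi(1)<\infty$, we use $X$, $\ep(\cdot)$ and $\ep_\infty$ from Section 2, and we assume that $\ep_\infty$ is small in terms of $\delta$. If $V(\infty)<\infty$, then $\ep_\infty=0$. Put
$$Y(s)=\max\{x:\varphi(e^{-x})\ge e^{-s}\},\qquad P(s)=Y(s)-\frac s{n-1}.$$
By \eqref{norm}, $P$ is non-negative and non-decreasing.

At each step we have equal cells of side $e^{-k}$. Each has mass $e^{-s}$, which is shared equally among its successors. We start with a similarity onto a half-space and one cell, with $k=k_0$ large and $s=nk_0$. Given the current $s$, put
$$s_i=s+i(n-1)\log q,\qquad h_i=\tfrac\delta2\big(P(s_i)-P(s_{i-1})\big).$$

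\emph{Case 1: $\sum_{i\ge1}q^{-i}(h_i-h_i^0)>0$.} Let $I$ be the first index for which the partial sum is non-negative. Decrease $h_I$ to get equality in \eqref{partial}, and apply Lemma \ref{cable} to all cells. We still have $h_I\ge h_I^0\ge C\log(s+I)$. So the depth increases by at most
\begin{equation}\label{cabledepth}
\frac{s_I-s}{n-1}+\delta\big(P(s_I)-P(s)\big).
\end{equation}

\emph{Case 2: otherwise.} Now $\sum q^{-i}h_i\le Cs^2$, and therefore
\begin{equation}\label{tail}
\Phi(e^{-Y(s)})\le\sum_{i\ge1}e^{-s_{i-1}/(n-1)}\big(Y(s_i)-Y(s_{i-1})\big)\le Cs^2e^{-s/(n-1)} .
\end{equation}
In particular, this case never occurs when $\Phi=\infty$. With $\theta=1-10\delta$, apply Lemma \ref{treeblock} to all cells, using the parameters
$$\ep=\theta^{-1}\max\{\ep(\theta k),k^{-2}\},\qquad T=\delta\min\{k,\ep^{1-n}\}.$$
The new value of $k$ lies between $k+T$ and $(1+2\delta)k$.

\emph{The density.} We estimate $nk-s$, the logarithm of the density of mass in the cells. The cable refinements add $O(s_i^{-2})$ at each level, and these terms are summable. A tree refinement adds at most $(\gamma_n/K+O(\delta))T\ep^{n-1}+CT^{-1/2}$. The last term is absorbed in the first when $T=\delta\ep^{1-n}$. It is summable over the steps with $T=\delta k$, and the terms $Tk^{-2(n-1)}$ are summable too. Also $\ep(\theta k)\le\ep(\theta u/(1+\delta))$ for $k\le u\le k+T$. For large $k_0$ we conclude that
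\begin{equation}\label{density}
0\le nk-s\le(\gamma_n/K+O(\delta))\big(V(k)-V(k_0/2)\big)+1\le\delta k .
\end{equation}
When $\Phi=\infty$, the term containing $V$ is absent.

\emph{The depth.} Let $x_{\rm t}$ be the total depth added by the tree refinements so far. By \eqref{cabledepth}, the cells have depth at most $x_{\rm t}+s/(n-1)+\delta P(s)$. Consider a step in Case 2. By \eqref{tail} and \eqref{density},
$$a(Y(s))\ge s/n-C\log s\ge(1-2\delta)k .$$
Hence $Y(s)\ge X((1-2\delta)k)\ge s/\delta$, the last inequality because $\ep_\infty$ is small. The step adds at most $(1+\delta)\big(X(\theta(k+T))-X(\theta k)\big)$ to $x_{\rm t}$. By the convexity of $X$, after the step we have
$$x_{\rm t}\le(1+\delta)X\big(\theta(1+\delta)k\big)\le(1-5\delta)Y(s)\le(1-4\delta)P(s).$$
So the new cells have depth at most $Y(s)$, where $e^{-s}$ is the mass of their \emph{parents}.

The inequality $x_{\rm t}\le(1-4\delta)P(s)$ persists, since $P$ is non-decreasing. After any step of either kind we have $P(s)\ge s/2$, so that $C\log s\le\delta P(s)$. Thus, in all later cable refinements, the sets of generation $i$ have diameter at least $e^{-Y(s_i)}$, and the new cells have depth at most $Y(s_I)$.

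\emph{The conclusion.} The embeddings are eventually constant on compact sets, so they converge to a $K$-quasiconformal mapping $f$. The masses define a measure $\nu$ on a Cantor set in $\partial\Hh^n$. At each of its points, $f$ has as its limit the common point of the corresponding cells.

The port of a cell of depth $x$ comes from a half-ball of radius at least $e^{-x}$. We therefore have successive generations of disjoint sets, each a ball or a boundedly distorted cube, with the following property. If the sets of one generation have mass $e^{-s}$, then those of the next have diameter at least $ce^{-Y(s+C)}$. Given a small $t$, take the last generation before this lower bound falls below $t$. A ball of radius $t$ meets boundedly many of its sets, and their mass is at most $C\varphi(t)$. Hence
$$\nu(B(\xi,t))\le C\varphi(t).$$
Similarly, cover a ball of radius $r=e^{-u}$ in the target by the first generation of cubes with side $e^{-k}\le r$. Then $k\le(1+2\delta)u+C$, and \eqref{density} gives
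$$f_*\nu(B(y,r))\le Cr^ne^{nk-s}\le Cr^n\exp\big((\gamma_n/K+O(\delta))V(u)\big).$$
For small $\delta$ the right side is at most $C\psi_A(r)$. If \eqref{div} fails, it is at most $Cr^n$. Every $\Lambda_\varphi$-null set $E$ is $\nu$-null. By the mass distribution principle, the limits of $f$ outside $E$ have positive $\Lambda_{\psi_A}$-measure, or positive volume, respectively.

\emph{The case $n=2$, $1\le K<K_0$.} Carry out the construction with $K'=K$. It yields a $2K_0$-quasiconformal mapping $F$. Let $\chi$ be the quasiconformal self-mapping of $\Hh^2$ fixing $e_2$ and $\infty$ whose complex dilatation equals that of $F$ where the dilatation of $F$ exceeds $K$, and is zero elsewhere. Then $f=F\circ\chi^{-1}$ is $K$-quasiconformal. We must estimate the depths after applying $\chi$.

The mapping $\chi$ increases a hyperbolic distance $t$ to at most $C_2(t+1)$, with $C_2$ absolute. The main term $T/\ep$ in Lemma \ref{treeblock} came from the axes of the capsules. Since $\rho_p\le\ep w$, the changes near marked points lie at hyperbolic distance at least $\log(1/\ep)-C$ from the axes. Apart from end pieces of bounded length, each point of an axis is thus the centre of a hyperbolic disc, of any prescribed radius, on which $\chi$ is conformal. By the Schwarz lemma, $\chi$ expands the axes by a factor as close to $1$ as we wish. The other terms were $o(T/\ep)$, so the depth bound of Lemma \ref{treeblock} is preserved, with a larger $C_0$.

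The depth added by the cable refinements is multiplied by at most $2C_2$. We compensate by dividing the numbers $h_i$ by $2C_2$. The term $s/(n-1)$ becomes $2C_2s$, and this is at most $\delta Y(s)$ when $\limsup\log\varphi(t)/\log t$ is small. So all depths still satisfy the required bound by $Y$. Since $\chi$ is quasisymmetric on the boundary, the estimate for $\nu$ holds for $\chi_*\nu$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spectrum}]
Let $t=2-\tau$. For a bounded univalent $f$, let $S(x)$ be the sum of $d_I^t$ over the dyadic arcs $I$ of length $e^{-x}$. By Koebe's theorem,
$$\beta_f(t)-t+1=\limsup_{x\to\infty}\frac{\log S(x)}x .$$
Consider the arcs with $r\le d_I<2r$, where $r=e^{-(1+\delta)k}$, and the boundary points nearest to the points $f(z_I)$. By \eqref{koebe}, a square of side $r$ accounts for boundedly many of these arcs. If $k\ge x^{1/3}$, apply Proposition \ref{key}, in finitely many charts, with $X\equiv x$ and $\ep\equiv\min\{\ep_0,k/x\}$. For smaller $k$ use the trivial bound $Cr^{-2}$. There are $O(x)$ dyadic values of $r$, and so
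$$S(x)\le e^{o(x)}\sup_{k\ge0}\exp\Big((1+\delta)\tau k-(\gamma_2-O(\delta))\,k\min\{\ep_0,k/x\}\Big).$$
For small $\tau$, independently of $f$, this gives $\beta_f(t)-t+1\le(1+O(\delta))\tau^2/(4\gamma_2)$.

For the lower bound, take the conformal example constructed above for the weight $\varphi(r)=r^{2\ep}$, where $\ep=\tau/(2\gamma_2)$. Compose it with a M\"obius transformation to make it bounded. Here $V(k)=\ep k$ and $Y(s)=s/(2\ep)$. For arbitrarily large $k$, \eqref{density} provides at least $c\exp\big(2k-(\gamma_2+O(\delta))\ep k\big)$ ports of radius $e^{-k-o(k)}$ and depth at most $k/\ep$. The preimages of their base points are hyperbolically separated. Hence
$$\sum_{x\le k/\ep+C}S(x)\ge\exp\Big(\big(\tau-(\gamma_2+O(\delta))\ep\big)k-o(k)\Big),$$
and $\beta_f(t)-t+1\ge(1-O(\delta))\tau^2/(4\gamma_2)$. Finally, $\gamma_2=\pi\kappa_2^2$, and the numerical bounds follow from \eqref{bounds}.
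\end{proof}

\end{document}
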